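\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Ah}{\widehat{A}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}

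\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{abstract}
We construct Quillen metrics and holomorphic torsion forms for arbitrary
families of compact Hermitian manifolds. They differ from the
zeta-regularized ones by a local term, which disappears in the K\"ahler
case. We show that the curvature theorem and anomaly formula of Bismut,
Gillet and Soul\'e, and the transgression formula of Bismut and K\"ohler,
then hold with no K\"ahler hypothesis. In differential $K$-theory, the
torsion form gives the difference between the holomorphic direct image and
the topological index. The proofs use an elliptic superconnection that is
not self-adjoint.
\end{abstract}

\title[Quillen metrics without the K\"ahler condition]{Quillen metrics and
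torsion forms without the K\"ahler condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Differential $K$-theory keeps track of a vector bundle together with its
Chern--Weil forms. Freed and Lott proved a families index theorem in this
theory \cite{FL}. Gorokhovsky and Lott showed that the pushforward is
represented by the Bismut superconnection itself, acting on a Hilbert
bundle \cite{GL}.

In complex geometry, the pushforward of interest is the direct image of
sheaves. It is tied to the Bismut superconnection by holomorphic analytic
torsion, whose theory has required the fibration to be K\"ahler, or nearly
so. The aim of this paper is to remove that requirement.

Let $\pi : M \to B$ be a proper holomorphic submersion whose fibers have
complex dimension $n$. Let $g$ be a Hermitian metric on the vertical
holomorphic tangent bundle $V^{1,0}$, and let $(E,h)$ be a Hermitian
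holomorphic vector bundle on $M$. Write $\Td(g)$ and $\ch(h)$ for the Todd
and Chern character forms of the Chern connections. Let
$\lambda(E) = \det R\pi_* E$ be the Knudsen--Mumford line bundle \cite{KM}.
For a fiber $X$, the corresponding line is
$\bigotimes_q (\det H^q(X,E))^{(-1)^q}$. Its Quillen metric \cite{Q1,RS} is
\begin{equation}
\| \cdot \|_Q^2 = \| \cdot \|_{L^2}^2 \prod_q ({\det}' \, \square_q)^{(-1)^q q},
\end{equation}
where $\square_q$ is the Kodaira Laplacian on $(0,q)$-forms and ${\det}'$ is
the zeta-regularized product of the nonzero eigenvalues.

There are three basic results in the K\"ahler theory :
\begin{enumerate}
\item The curvature theorem of Bismut, Gillet and Soul\'e, which computes
$c_1(\lambda(E), \|\cdot\|_Q)$ \cite{BGS1,BGS2,BGS3}.
\item Their anomaly formula, which compares the Quillen metrics coming from
two K\"ahler metrics.
\item The extension of both results to forms of all degrees, due to Bismut
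and K\"ohler \cite{BK}.
\end{enumerate}
They are part of the analytic foundation of the arithmetic Riemann--Roch
theorem \cite{GS}. We prove all three for arbitrary Hermitian metrics. Our
first theorem contains (1) and (2). In it, $\widetilde{\Td\ch}$ is the
Bott--Chern class, normalized as in \eqref{eq:BC}.

\begin{theorem} \label{thm1}
To each compact Hermitian manifold $(X,g)$ with a Hermitian holomorphic
vector bundle $(E,h)$ one can attach a real number $\kappa(g,h)$, so that
the following hold for the metric
$\|\cdot\|_{g,h}^2 = e^{\kappa(g,h)} \|\cdot\|_Q^2$.
\begin{enumerate}
\item $\kappa(g,h)$ is the integral over $X$ of a universal local expression
in $g$, $h$ and finitely many of their derivatives. It vanishes if $g$ is
K\"ahler.
\item For any proper holomorphic submersion $\pi : M \to B$, and any $g$ and
$h$, the metric $\|\cdot\|_{g,h}$ on $\lambda(E)$ is smooth and
\begin{equation}
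c_1 \left( \lambda(E), \|\cdot\|_{g,h} \right) =
\left[ \int_{M/B} \Td(g) \ch(h) \right]^{(1,1)}
\end{equation}
as differential forms.
\item If $(g,h)$ and $(g',h')$ are two choices of metrics over $X$ then
\begin{equation}
\log \frac{\|\cdot\|^2_{g',h'}}{\|\cdot\|^2_{g,h}} =
- \int_X \widetilde{\Td \ch}(g,h;g',h').
\end{equation}
\end{enumerate}
\end{theorem}

If $X$ admits a K\"ahler metric then part (3) could be used as a definition
of $\|\cdot\|_{g,h}$. The main content of the theorem concerns manifolds
that admit none.

For forms of higher degree, let $\omega$ be a real $(1,1)$-form on $M$ that
is positive on the fibers. It determines $g$ and a horizontal distribution.
We do not assume that it is closed. Put
$d^c = (\partial - \db)/4\pi i$. Let $P(B)$ be the space of real forms on
$B$ that are sums of forms of type $(p,p)$, and let $P^0(B)$ be the subspace
of those that can be written as $\partial \chi_1 + \db \chi_2$.

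\begin{theorem} \label{thm2}
Suppose that the dimensions of the fiberwise cohomology groups of $E$ are
locally constant. There is a form $\cT(\omega,h) \in P(B)$, whose
construction commutes with holomorphic base change, with the following
properties.
\begin{enumerate}
\item If $h_{L^2}$ is the $L^2$-metric on $R\pi_* E$ then
\begin{equation}
dd^c \, \cT(\omega,h) = \ch(R\pi_* E, h_{L^2}) - \int_{M/B} \Td(g) \ch(h).
\end{equation}
\item For two choices of data, we have modulo $P^0(B)$
\begin{align}
\cT(\omega',h') - \cT(\omega,h) = {} &
\widetilde{\ch}(R\pi_*E; h_{L^2}, h'_{L^2}) \\
& - \int_{M/B} \widetilde{\Td \ch}(g,h;g',h'). \notag
\end{align}
\item If $d\omega = 0$ then $\cT(\omega,h)$ equals the Bismut--K\"ohler
torsion form modulo $P^0(B)$.
\end{enumerate}
\end{theorem}

Proposition \ref{prop:cone} gives a version of part (1) in which the
dimensions are allowed to jump.

The form $\cT$ also compares the two pushforwards mentioned at the outset.
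Let $\check{K}^0(B)$ be the differential $K$-group, and let $a$ be the usual
map to it from odd forms. Let $\pi_!$ be the topological index of \cite{FL},
with the orientation adjusted so that its index density is $\Td(g)$; see
\eqref{eq:shriek}.

\begin{theorem} \label{thm3}
In the setting of Theorem \ref{thm2}, suppose that $B$ is compact. Give $E$
and $R^q \pi_* E$ their Chern connections. Then in $\check{K}^0(B)$,
\begin{equation}
\sum_q (-1)^q [R^q \pi_* E] = \pi_! [E] + a \left( d^c \cT(\omega,h) \right).
\end{equation}
\end{theorem}

We now describe the closest earlier work. Patodi's local Riemann--Roch
theorem \cite{Pa} fails for general Hermitian metrics \cite{Gi}. Bismut
proved a local index theorem for Dirac operators that are modified by a
closed real $3$-form, and deduced a local Riemann--Roch theorem when
$\db \partial \omega = 0$ \cite{Bi89}. For general $\omega$, he used a
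hypoelliptic deformation to prove the Riemann--Roch--Grothendieck formula
for submersions in Bott--Chern cohomology \cite{Bi13}. Bismut, Shen and Wei
extended this to coherent sheaves and arbitrary maps of compact complex
manifolds \cite{BSW}.

It follows from \cite{Bi13} that on a given base, the equations in Theorem
\ref{thm1}.(2) and Theorem \ref{thm2}.(1) have some solution. When $B$ is a
polydisc, this is automatic. What we add is a canonical solution, which in
degree zero is an invariant of a single fiber and differs from the
Ray--Singer torsion by a local term. We do not know of such a statement in
the literature.

The proof stays within elliptic theory. Let $\B$ be the Bismut
superconnection, let $m$ denote the Clifford action of forms on $M$, and put
$\beta = -i\omega/4$. The superconnection of Hodge theory is
$\B + m(\db\beta - \partial\beta)$. Getzler's rescaling applies to
$\B + m(H)$ when the $3$-form $H$ is closed, which here means
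$\db\partial\omega = 0$. However, the term $m(\partial \beta)$ contributes
to $\db^*$ and not to $\db$. Reversing its sign leaves the Dolbeault complex
unchanged and replaces $H$ by the exact form $d\beta$. The price is that
self-adjointness is lost. Thus there are three superconnections :
\begin{enumerate}
\item $\B$, which is unitary and has a small time limit.
\item $\B + m(\db\beta - \partial\beta)$, which is unitary and holomorphic.
\item $\B + m(d\beta)$, which is holomorphic and has a small time limit.
\end{enumerate}
Any two of them share a property, and this property persists along the
segment joining them. We obtain $\kappa$ by integrating a Chern character
form over the triangle that they span. The third superconnection and this
triangle are the new ingredients.

Section \ref{sect2} contains preliminaries. In Section \ref{sect3} we prove
the local index theorem that we need, following the method of \cite{Bi89}.
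The triangle is treated in Section \ref{sect4}. Theorems \ref{thm1} and
\ref{thm2} are proved in Section \ref{sect5}, and Theorem \ref{thm3} in
Section \ref{sect6}.

As an application, the BCOV metric \cite{BCOV,EFM,FLY} exists on all compact
complex manifolds with trivial canonical bundle. These include threefolds
diffeomorphic to connected sums of copies of $S^3 \times S^3$ \cite{Fr},
which are not K\"ahler.

\begin{corollary} \label{cor1}
Suppose that the fibers of $\pi$ are connected, of positive dimension, and
have trivial canonical bundle. Let $\chi$ be their Euler characteristic.
Then $\bigotimes_p \lambda(\Omega^p_{M/B})^{(-1)^p p}$ has a smooth metric
whose value at $y \in B$ only depends on the complex manifold
$\pi^{-1}(y)$, and whose first Chern form is
$\frac{\chi}{12} \, c_1(\pi_* K_{M/B}, h_{L^2})$.
\end{corollary}

We leave the following problems open.\\
1. Prove the immersion formula of Bismut and Lebeau \cite{BL} for the metrics
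$\|\cdot\|_{g,h}$.\\
2. Prove a composition formula for the forms $\cT$.\\
3. Find a closed expression for $\kappa$, which we only give in terms of heat
coefficients.

Each section opens with a summary of its contents.

\section{Superconnections} \label{sect2}

This section fixes our conventions. Subsection \ref{sub2.1} recalls Chern
character forms and their small time expansions. In Subsection \ref{sub2.2}
the base is a complex manifold. There we introduce a grading by weight and
prove two elementary lemmas about it.

\subsection{Chern character and transgression} \label{sub2.1}

Differential forms are complex unless stated otherwise, and brackets of
operators are supercommutators. Let $\pi : M \to B$ be a proper submersion
of smooth manifolds, with a metric on the fibers and a horizontal
distribution. Let $\cH \to B$ be the bundle of fiberwise smooth sections of
a $\Z_2$-graded Hermitian vector bundle on $M$, with its $L^2$-metric. Its
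completion is a Hilbert bundle in the sense of \cite{GL}. We also allow
$\cH$ to have an additional summand of finite rank.

Up to smoothing operators, each superconnection $\A = \sum_k \A_{[k]}$
\cite{Q2} that we use has the following form. The term $\A_{[0]}$ is a
family of Dirac-type operators, not necessarily self-adjoint. The term
$\A_{[1]}$ comes from a connection over $M$, and the higher terms are bundle
endomorphisms over $M$. Then $\A^2$ is a family of generalized Laplacians,
up to smoothing operators. For $\tau > 0$, $e^{-\tau \A^2}$ is a smooth
family of smoothing operators
\cite[Chapter 2 and Appendix to Chapter 9]{BGV}. If
$Y \in \Omega(B; \End \cH)$ is a bundle endomorphism plus a smoothing
operator then \cite[Lemma 9.15]{BGV}
\begin{equation} \label{eq:dstr}
d \Str \left( Y e^{-\A^2} \right) = \Str \left( [\A,Y] e^{-\A^2} \right).
\end{equation}

Let $\varphi$ multiply $2k$-forms by $(2\pi i)^{-k}$, and put
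$\Ch(\A) = \varphi \Str e^{-\A^2}$. For a family $\A(u)$, define the
transgression form $\gamma(u)$ by
\begin{equation}
\Ch(du \wedge \partial_u + \A(u)) = \Ch(\A(u)) + du \wedge \gamma(u).
\end{equation}
Then $\partial_u \Ch(\A(u)) = d\gamma(u)$. In degree $2k-1$,
\begin{equation} \label{eq:gamma}
\gamma = - (2\pi i)^{-k} \Str \left( (\partial_u \A) \, e^{-\A^2} \right).
\end{equation}

Let $\delta_t$ multiply $k$-forms on $B$ by $t^{-k}$, and put
\begin{equation}
\A_t = t \, \delta_t \A \delta_t^{-1} = \sum_k t^{1-k} \A_{[k]}.
\end{equation}
We have
$\Str( \delta_t Y \delta_t^{-1} e^{-\A_t^2}) = \delta_t \Str(Y e^{-t^2 \A^2})$.
As $t \to 0$, this has an asymptotic expansion in integer powers of $t$, in
the $C^\infty$-topology on $B$. When there are no smoothing terms, this is
the usual heat expansion \cite[Theorems 2.30 and 2.48]{BGV}, and its
coefficients are fiber integrals of local expressions. By Duhamel's formula,
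smoothing terms change the kernel of $e^{-\tau \A^2}$ by a kernel that is
smooth up to $\tau = 0$, so the expansion persists. We write $\CT$ for the
coefficient of $t^0$.

Let $*$ be the conjugate-linear, order-reversing involution of
$\Omega(B; \End \cH)$ that is the adjoint on $\End \cH$ and is $-1$ on real
$1$-forms. We call $\A$ \emph{unitary} if $\A = \nabla + Y$ with $\nabla$ a
unitary connection and $Y^* = Y$. In this case $(\A^2)^* = \A^2$. As $*$ acts
on $2k$-forms as $(-1)^k$ times complex conjugation, the form
$\varphi \Str(Y' e^{-\A^2})$ is real whenever $Y'$ is even and
$(Y')^* = Y'$. In particular, $\Ch(\A)$ is real.

\subsection{Weights} \label{sub2.2}

Suppose that $B$ is a complex manifold and that the grading of $\cH$ comes
from a bounded orthogonal $\Z$-grading, with number operator $N$. Give
$\Omega^{p,q}(B)$ the weight $q-p$, and give $\Omega^{p,q}(B; \cH^j)$ the
weight $q-p+j$. An operator has weight $w$ if it raises weights by $w$. A
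superconnection is a finite sum of components of odd weight. The supertrace
preserves weights and $*$ reverses them. We say that a form or operator has
negative weight if all of its nonzero components do.

\begin{definition}
A superconnection $\A$ is \emph{holomorphic} if it is the sum of an operator
$\A''$ of weight one, with $(\A'')^2 = 0$, and an operator of negative
weight.
\end{definition}

If $\A$ is holomorphic and unitary then $\A = \A'' + \A'$, where $\A'$ has
weight $-1$ and is determined by $\A''$. In this case $\A^2$ has weight zero.
We call $\A$ the \emph{Chern superconnection} of $\A''$.

The second part of the next lemma is the Bott--Chern double transgression,
as in \cite{BGS1}.

\begin{lemma} \label{lem:trans}
Let $\A(u)$ be a smooth family of holomorphic superconnections.
\begin{enumerate}
\item If $\A''$ is independent of $u$ then $\gamma(u)$ has negative weight.
\item Suppose that each $\A(u)$ is unitary and that
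$\partial_u \A'' = [Y, \A'']$, where $Y = Y^*$ has weight zero. Then
$\varphi \Str(Y e^{-\A^2}) \in P(B)$ and
\begin{equation}
\gamma(u) = -2 \, d^c \, \varphi \Str \left( Y e^{-\A^2} \right).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1). As $(\A'')^2 = 0$, the operator $\A^2$ does not raise weights. By
uniqueness for the heat equation, neither does $e^{-\A^2}$. Since
$\partial_u \A$ has negative weight, the claim follows from \eqref{eq:gamma}.

(2). The form $\varphi \Str(Y e^{-\A^2})$ is real and has weight zero. Taking
adjoints gives $\partial_u \A' = [\A', Y]$, so
$\partial_u \A = [\A' - \A'', Y]$. Separating \eqref{eq:dstr} by weight, we
obtain
\begin{equation}
\Str \left( (\partial_u \A) e^{-\A^2} \right) =
(\partial - \db) \Str \left( Y e^{-\A^2} \right).
\end{equation}
Now use \eqref{eq:gamma}.
\end{proof}

The following observation is the one that underlies Burgos' description of
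real Deligne cohomology by $(p,p)$-forms \cite{Bu}.

\begin{lemma} \label{lem:dc}
Let $\mu$ be a real odd form and let $\sigma$ be an even form, with weight
zero component $\sigma_0$. If $\mu + d\sigma$ has negative weight then
$\mu + 4\pi \, d^c \Imag \sigma_0$ is exact.
\end{lemma}
\begin{proof}
Let $\mu_+$ and $\sigma_+$ be the sums of the components of positive weight.
The weights of $\sigma$ are even, while $\db$ and $\partial$ have weights $1$
and $-1$. So the hypothesis says that $\mu_+ = -\db \sigma_0 - d\sigma_+$.
As $\mu$ is real and odd, $\mu = \mu_+ + \overline{\mu_+}$. Hence
\begin{equation}
\mu = i (\partial - \db) \Imag \sigma_0 - d \Real(\sigma_0 + 2\sigma_+).
\end{equation}
Since $i(\partial - \db) = -4\pi d^c$, this proves the lemma.
\end{proof}

\section{A local index theorem} \label{sect3}

No complex structure is used in this section. Subsection \ref{sub3.1} lists
the properties of the Bismut superconnection that we need. In Subsection
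\ref{sub3.2} we add a closed complex $3$-form to it and compute the small
time limit of the Chern character.

\subsection{The Bismut superconnection} \label{sub3.1}

Let $\pi : M \to B$ be a proper submersion with fibers of dimension $2n$. Fix
a metric $g$ on $V = \Ker d\pi$ and a horizontal distribution. Let
$\nabla^V$ be the projection to $V$ of the Levi-Civita connection of
$g \oplus \pi^* g^B$; it is independent of the metric $g^B$ on $B$. Suppose
that $V$ has a spin$^c$ structure, with spinor bundle $S$ and characteristic
line bundle $L$. Let $E$ be a Hermitian vector bundle on $M$. Give $L$ and
$E$ unitary connections, with curvatures $R^L$ and $R^E$, and put
$F = \frac12 R^L + R^E$.

Let $\cH$ be the bundle of fiberwise sections of $S \otimes E$. Then
$\Omega(B; \cH)$ is the space of sections of
$\E = \pi^* \Lambda T^*_{\C} B \, \widehat{\otimes} \, S \otimes E$. A
covector $\xi$ on $M$ acts on $\E$ by an operator $m(\xi)$. Its horizontal
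part acts by exterior multiplication. Its vertical part acts by Clifford
multiplication $c$, where $c(\xi)^2 = -|\xi|^2$ for real $\xi$. We extend
$m$ to all forms by antisymmetrization. Let $\{e_i\}$ be a local orthonormal
frame of $V$ and let $\iota_i$ be contraction with $e_i$. For a form $\eta$,
\begin{align} \label{eq:cliff}
m(\xi) m(\eta) & = m(\xi \wedge \eta) - \sum_i \xi(e_i) \, m(\iota_i \eta), \\
[m(\xi), m(\eta)] & = -2 \sum_i \xi(e_i) \, m(\iota_i \eta). \notag
\end{align}
The curvature matrix of a connection $\nabla$ on $V \otimes \C$ is
$\Omega_{ij} = g(\nabla^2 e_j, e_i)$.

The Bismut superconnection $\B$ has the following properties
\cite{Bi86}, \cite[Sections 10.1--10.3]{BGV}.
\begin{enumerate}
\item[(B1)] Let $\{y^a\}$ be coordinates on $B$, and let $U_a$ be the
horizontal lift of $\partial/\partial y^a$. Then
\begin{align}
\B = {} & D + \sum_a dy^a \left( \nabla^{S \otimes E}_{U_a} + \tfrac12 \dv U_a \right) \\
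& + \tfrac14 \sum_{a<b} dy^a dy^b \, c \left( g([U_a,U_b], \cdot) \right). \notag
\end{align}
Here $D$ is the fiberwise Dirac operator, and $\dv U$ is the logarithmic Lie
derivative of the vertical volume form along $U$. In particular, $\B$ is
unitary.
\item[(B2)] There is a torsion-free connection $\nabla^0$ on $TM$ that
preserves $V$ and restricts to $\nabla^V$, and a connection $\nabla^{\E}$ on
$\E$ with $[\nabla^{\E}_Z, m(\eta)] = m(\nabla^0_Z \eta)$, such that
$\B = \sum_A m(e^A) \nabla^{\E}_{e_A}$. The sum is over dual frames of $TM$
and $T^*M$.
\item[(B3)] $\B^2 = \Delta^{\E} + \frac14 \mathrm{scal} + m(F)$, where
$\Delta^{\E}$ is the fiberwise connection Laplacian of $\nabla^{\E}$.
\item[(B4)] The curvature of $\nabla^{\E}$, evaluated on $(e_i,e_j)$, is
$-\frac12 m(\Omega^V_{ij}) + F(e_i,e_j)$, where $\Omega^V$ is the curvature
matrix of $\nabla^V$.
\end{enumerate}
By (B2) and \eqref{eq:cliff}, any form $\eta$ on $M$ satisfies
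\begin{equation} \label{eq:comm}
[\B, m(\eta)] = m(d\eta) - \sum_i m(\iota_i \nabla^0_{e_i} \eta)
- 2 \sum_i m(\iota_i \eta) \nabla^{\E}_{e_i}.
\end{equation}

\subsection{Closed three-forms} \label{sub3.2}

Given a complex $3$-form $H$ on $M$, define a connection $\nabla^H$ on
$V \otimes \C$ by
\begin{equation} \label{eq:nablaH}
g(\nabla^H_Z v, w) = g(\nabla^V_Z v, w) - 2H(Z,v,w).
\end{equation}
It preserves the complex bilinear extension of $g$. For any such connection
$\nabla$, with curvature matrix $\Omega$, put
\begin{equation}
\Ah(\nabla) = \varphi \, {\det}^{1/2} \left( \frac{\Omega/2}{\sinh(\Omega/2)} \right).
\end{equation}
If $H$ is real then $m(H)^* = m(H)$, so $\B + m(H)$ is unitary.

For a single manifold and real $H$, the next result is due to Bismut
\cite{Bi89}. A version for holomorphic families is in \cite{Bi13}. We need
arbitrary families and complex $H$, so we include the proof.

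\begin{proposition} \label{prop:local}
If $dH = 0$ and $\A = \B + m(H)$ then
\begin{equation}
\lim_{t \to 0} \Ch(\A_t) =
\int_{M/B} \Ah(\nabla^H) \, e^{c_1(\nabla^L)/2} \ch(\nabla^E).
\end{equation}
\end{proposition}

Define a connection on $\E$, along the fibers, by
$\nabla'_v = \nabla^{\E}_v + m(\iota_v H)$. Let $\Delta'$ be its connection
Laplacian. We first show that (B3) and (B4) have analogs for $\A$.

\begin{lemma} \label{lem:lich}
Suppose that $dH = 0$.
\begin{enumerate}
\item $\A^2 - \Delta' - m(F)$ is a scalar function.
\item The curvature of $\nabla'$, evaluated on $(e_i,e_j)$, is
$-\frac12 m(\Omega_{ij}) + F(e_i,e_j)$, where $\Omega$ is the curvature
matrix of $\nabla^H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). Expanding $\Delta'$ and using (B3) and \eqref{eq:comm} gives
\begin{equation}
\A^2 = \Delta' + \tfrac14 \mathrm{scal} + m(F) + m(dH) +
m(H)^2 + \sum_i m(\iota_i H)^2.
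\end{equation}
The last two terms are images under $m$ of even forms of degree at most six.
They are fixed by the anti-automorphism that reverses products of covectors.
This acts by $-1$ in degrees two and six, so those components vanish. By
\eqref{eq:cliff}, the degree four component of $m(H)^2$ is
$-\sum_i m(\iota_i H \wedge \iota_i H)$. It cancels the degree four component
of the last term. Only a scalar remains.

(2). Put $H_{ij} = \iota_j \iota_i H$, a matrix of $1$-forms on $M$. Then
$\nabla^H = \nabla^V + 2(H_{ij})$, so
\begin{equation} \label{eq:curv}
\Omega_{ij} = \Omega^V_{ij} + 2 (d^{\nabla} H)_{ij} + 4 \sum_k H_{ik} \wedge H_{kj},
\end{equation}
where $(d^\nabla H)_{ij} = \sum_A e^A \wedge \iota_j \iota_i \nabla^0_{e_A} H$.
The curvatures of $\nabla'$ and $\nabla^{\E}$, on $(e_i,e_j)$, differ by
\begin{equation} \label{eq:diff}
m \left( \iota_j \nabla^0_{e_i} H - \iota_i \nabla^0_{e_j} H \right) +
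[m(\iota_i H), m(\iota_j H)].
\end{equation}
As $\nabla^0$ is torsion-free,
\begin{equation}
0 = \iota_j \iota_i dH =
\iota_j \nabla^0_{e_i} H - \iota_i \nabla^0_{e_j} H + (d^\nabla H)_{ij}.
\end{equation}
For $2$-forms $\eta$ and $\eta'$, equation \eqref{eq:cliff} gives
$[m(\eta), m(\eta')] = 2\sum_k m(\iota_k \eta \wedge \iota_k \eta')$. Hence
\eqref{eq:diff} equals
\begin{equation}
- m \Big( (d^\nabla H)_{ij} + 2 \sum_k H_{ik} \wedge H_{kj} \Big).
\end{equation}
The claim follows from (B4) and \eqref{eq:curv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We use Getzler's argument \cite{Ge}, \cite[Section 10.4]{BGV}, in a form
that makes no use of self-adjointness. Filter the algebra
$m(\Lambda T^*_{\C} M) \otimes \End E$ by the degree of forms. Both
$\nabla^{\E}$ and the commutator with $m(\iota_v H)$ preserve the filtration.
Hence parallel transport by $\nabla'$ preserves it.

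Fix a point of a fiber and take normal coordinates $x$ on the fiber, centered
there. Trivialize $\E$ by radial parallel transport with respect to
$\nabla'$. Let $\jmath(x) \, dx$ be the volume form. The kernel of
$e^{-\tau \A^2}$ at $(x,0)$ has the expansion
$(4\pi\tau)^{-n} e^{-|x|^2/4\tau} \sum_l \tau^l a_l(x)$, where
$a_0 = \jmath^{-1/2}$ and
\begin{equation} \label{eq:rec}
(l + x \cdot \partial_x) (\jmath^{1/2} a_l) = - \jmath^{1/2} \A^2 a_{l-1}.
\end{equation}

Pass to Taylor series in $x$. Give $\partial/\partial x^i$ order $1$, give
$x^i$ order $-1$, and give $m(\eta)$ order $\deg \eta$. In our
trivialization, the connection form of $\nabla'$ is a radial integral of its
curvature. By Lemma \ref{lem:lich}.(2), $\nabla'_{\partial/\partial x^i}$
therefore has order one, with leading part
$\partial/\partial x^i + \frac14 \sum_j \Omega_{ij} x^j$. By Lemma
\ref{lem:lich}.(1), $\A^2$ has order two, with leading part
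\begin{equation} \label{eq:model}
- \sum_i \Big( \frac{\partial}{\partial x^i} + \frac14 \sum_j \Omega_{ij} x^j \Big)^2 + F.
\end{equation}
Here $\Omega$ and $F$ are evaluated at $x=0$ and act by exterior
multiplication. By induction, $a_l$ has order at most $2l$, and its part of
order $2l$ satisfies \eqref{eq:rec} for the operator \eqref{eq:model}, with
$\jmath = 1$. Mehler's formula \cite[Section 4.2]{BGV} applies to any
antisymmetric matrix with entries in a commutative algebra. It shows that the
sum of these leading parts, at $x=0$, is
\begin{equation}
{\det}^{1/2} \left( \frac{\Omega/2}{\sinh(\Omega/2)} \right) e^{-F}.
\end{equation}

The supertrace on $S$ vanishes on products of fewer than $2n$ vertical
covectors, and equals $(-2i)^n$ on $c(e^1) \cdots c(e^{2n})$. Thus $a_l(0)$
contributes to the $k$-form component of
$\Str e^{-\A_t^2} = \delta_t \Str e^{-t^2 \A^2}$ only if $2l \ge 2n+k$, and it
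does so with the factor $t^{2l-2n-k}$. In the limit only the leading parts
survive. As $(4\pi)^{-n} (-2i)^n = (2\pi i)^{-n}$, the proposition follows.
\end{proof}

\section{Hermitian fibrations} \label{sect4}

This section contains the main construction. In Subsection \ref{sub4.1} we
show that the exact form $d\beta$ leads to a holomorphic superconnection on
$\cH$, and to a connection on $V \otimes \C$ that is compatible with the
holomorphic structure. Subsection \ref{sub4.2} defines the local term
$\kappa$ and computes $dd^c \kappa$. Subsection \ref{sub4.3} treats the
K\"ahler case.

\subsection{Holomorphic superconnections} \label{sub4.1}

Let $\pi$, $\omega$ and $(E,h)$ be as in the introduction. Put
$g(Z,Z') = \omega(Z,JZ')$. This is a symmetric tensor on $M$ that is positive
on $V$. We take the $g$-orthogonal complement of $V$ as the horizontal
distribution. Put
\begin{equation}
\beta = -\tfrac{i}{4} \omega = \beta^V + \beta^H, \qquad Q = g + 4\beta,
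\end{equation}
where $\beta^V$ and $\beta^H$ are the vertical and horizontal parts of
$\beta$. Then
\begin{equation} \label{eq:Q}
Q(Z,Z') = 2 g(Z^{1,0}, Z').
\end{equation}

We use the spinor bundle $S = \Lambda (V^{0,1})^*$, graded by degree, with
$c(\xi) = \sqrt{2} \, \xi \wedge$ for $\xi \in (V^{0,1})^*$ and
$c(g(v,\cdot)) = -\sqrt{2} \, \iota_v$ for $v \in V^{0,1}$. The bundles
$L = \det V^{1,0}$ and $E$ carry their Chern connections. If $\eta$ has type
$(p,q)$ on $M$ then $m(\eta)$ has weight $q-p$.

Let $\nabla^{C}$ be the Chern connection of $V^{1,0}$, regarded as a real
orthogonal connection on $V$ and extended to $V \otimes \C$.

\begin{lemma} \label{lem:hol}
The connections $\nabla^{d\beta}$ and $\nabla^C$ have the same $(0,1)$-part.
\end{lemma}
\begin{proof}
Use holomorphic coordinates on $M$ in which $\pi$ is a projection. Let $Z$,
$v$ and $w$ be holomorphic or antiholomorphic coordinate vector fields, with
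$v$ and $w$ vertical. Koszul's formula and \eqref{eq:nablaH} give
\begin{equation}
2 g(\nabla^{d\beta}_Z v, w) = Z \, Q(w,v) + v \, Q(Z,w) - w \, Q(Z,v).
\end{equation}
If $Z$ has type $(0,1)$ then by \eqref{eq:Q} this says that
$g(\nabla^{d\beta}_Z v, w) = Z \, g(v, w^{1,0})$. The Chern connection
satisfies the same equation, since it preserves $g$ and types, and
$\nabla^C_Z$ annihilates holomorphic vector fields.
\end{proof}

The horizontal distribution identifies $\Omega^{p,*}(B; \cH)$ with
$\Omega^{0,*}(M; \pi^* \Omega^p_B \otimes E)$. So the Dolbeault operator of
$M$ acts on $\Omega(B;\cH)$, with weight one. In holomorphic coordinates on
$B$ it is
\begin{equation} \label{eq:dbar}
\db^M = \db^X + \sum_a d\overline{y}^a \, \cL_{\overline{U}_a} -
\sum_{a<b} d\overline{y}^a d\overline{y}^b \, \iota_{[\overline{U}_a, \overline{U}_b]}.
\end{equation}
Here $\db^X$ is the fiberwise operator. The Lie derivative
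$\cL_{\overline{U}_a}$ preserves $V^{0,1}$, and it acts on $E$ through the
holomorphic structure. Put
\begin{equation} \label{eq:rho}
\rho_t = (\sqrt{2} \, t)^N e^{-\beta^H/t^2}, \qquad
N_t = t \, (\partial_t \rho_t) \rho_t^{-1} = N + 2 t^{-2} \beta^H.
\end{equation}
Both operators have weight zero, and $N_t^* = N_t$.

For $z=-1$, the following proposition is a form of Bismut's comparison of the
Dolbeault and Levi-Civita superconnections \cite{Bi13}; see \cite{BGS2} for
the K\"ahler case. Since the constants matter, we derive it from the formula
for a single manifold.

\begin{proposition} \label{prop:dolb}
For every $z \in \C$, the superconnection
$\A = \B + m(\db \beta + z \, \partial \beta)$ is holomorphic, and
$(\A_t)'' = \rho_t \, \db^M \rho_t^{-1}$.
\end{proposition}
\begin{proof}
As $m(\partial \beta)$ has weight $-1$, we can take $z=1$. By
\eqref{eq:dbar}, the formula for general $t$ follows from that for $t=1$ by
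rescaling. Since $\nabla^0$ preserves horizontal forms, \eqref{eq:comm} gives
$[\B, m(\beta^H)] = m(d\beta^H)$. Also, $m(\beta^H)$ commutes with every
$m(\eta)$. Hence
\begin{equation}
\B + m(d\beta) = e^{-\beta^H} \left( \B + m(d\beta^V) \right) e^{\beta^H},
\end{equation}
and we can assume that $\beta^H = 0$. After conjugating by $2^{N/2}$, we have
$c(\xi) = \xi \wedge$ and $c(g(v,\cdot)) = -2\iota_v$. We must then show that
the part of $\B + m(d\beta)$ of positive weight is \eqref{eq:dbar}. We
consider each form degree on $B$ separately. The letters $U$ and $U'$ denote
horizontal lifts of holomorphic or antiholomorphic coordinate fields. Note
that $\iota_U \beta = 0$.

\emph{Degree zero.} Before the conjugation, we have on each fiber
\begin{equation}
D + \tfrac{i}{4} \, c \left( (\partial - \db) \omega \right) =
\sqrt{2} \left( \db^X + \db^{X*} \right)
\end{equation}
by \cite[Theorem 2.2]{Bi89}; see also \cite[Theorem 1.4.5]{MM}. The left-hand
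side is $D + c(\db\beta - \partial\beta)$, which gives the claim.

\emph{Degree one.} In the direction $U$ we have the operator
$\nabla'_U + \frac12 \dv U$, where
$\nabla'_U = \nabla^{S \otimes E}_U + c( (\iota_U d\beta)|_V )$. By
\eqref{eq:cliff}, $\nabla'_U$ is the covariant derivative on spinors that is
associated to $\nabla^{-d\beta}$, $\nabla^L$ and $\nabla^E$. Koszul's formula
gives
\begin{equation}
g(\nabla^{-d\beta}_U v, w) = g([U,v],w) + \tfrac12 (\cL_U Q)(v,w).
\end{equation}
If $v$ is a section of $V^{0,1}$ then $Q(v,\cdot) = 0$, so
$(\cL_U Q)(v,w) = -Q([U,v],w)$. Thus
$\nabla^{-d\beta}_U v = [U,v]^{0,1}$, and so
\begin{equation} \label{eq:iota}
[\nabla'_U, \iota_v] = \iota_{[U,v]^{0,1}}.
\end{equation}
The components of $\nabla'_U$ have degrees $2$, $0$ and $-2$ on $S$. The
first is exterior multiplication by a $2$-form, which vanishes by
\eqref{eq:iota}. Hence the directions of type $(1,0)$ only contribute terms
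of negative weight.

Now let $U$ have type $(0,1)$. By \eqref{eq:iota}, the difference between the
degree zero component of $\nabla'_U$ and $\cL_U$ commutes with all
contractions. The two operators agree on $E$, so the difference is a scalar.
To find it, recall that as a module over $\mathfrak{gl}(V^{0,1})$, the spin
representation is $\Lambda (V^{0,1})^* \otimes (\det V^{0,1})^{1/2}$. Thus
locally
\begin{equation}
S = \Lambda (V^{0,1})^* \otimes (\det V^{0,1} \otimes L)^{1/2},
\end{equation}
where $\det V^{0,1} \otimes L = \det(V \otimes \C)$ is trivialized by the
dual of the volume form. The derivative along $U$ is $\cL_U$ on $V^{0,1}$. It
is also induced by $\cL_U$ on $L$, because the holomorphic structure of
$V^{1,0} = (V \otimes \C)/V^{0,1}$ is. So it multiplies the dual of the
volume form by $-\dv U$. The scalar is therefore $-\frac12 \dv U$, and it
cancels the term $\frac12 \dv U$.

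\emph{Degree two.} We have $d\beta(U,U',v) = -\beta([U,U'],v)$. By (B1), the
coefficient in the directions $(U,U')$ is
\begin{equation}
\tfrac14 \, c \left( (g - 4\beta)([U,U'], \cdot) \right) =
\tfrac12 \, c \left( g([U,U']^{0,1}, \cdot) \right) = - \iota_{[U,U']^{0,1}}.
\end{equation}
If $U$ and $U'$ both have type $(0,1)$ then this gives the last term of
\eqref{eq:dbar}. Otherwise it gives a term of negative weight.

Finally, $d\beta$ vanishes on three horizontal vectors, so there is no term
of degree three.
\end{proof}

\subsection{The local term} \label{sub4.2}

Put
\begin{equation}
\D = \B + m(\db \beta - \partial \beta).
\end{equation}
The form $\db\beta - \partial\beta$ is real. By Proposition \ref{prop:dolb},
$\D_t$ is the Chern superconnection of $\rho_t \db^M \rho_t^{-1}$. Define
elements of $P(B)$ by
\begin{align}
\alpha_t & = \Ch(\D_t), & \alpha_0 & = \CT \alpha_t, \\
\theta_t & = \varphi \Str \left( N_t e^{-\D_t^2} \right), & \theta_0 & = \CT \theta_t. \notag
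\end{align}
The forms $\alpha_t$ need not converge as $t \to 0$. Our goal is to compare
$\alpha_0$ with $\int_{M/B} \Td(g) \ch(h)$.

Let $(r,s)$ be coordinates on $\R^2$. Let $\Sigma$ be the triangle with
vertices $p_0 = (0,0)$, $p_1 = (1,0)$ and $p_2 = (0,1)$, and let
$\Sigma_{ij}$ be the edge from $p_i$ to $p_j$. The $1$-form
\begin{equation}
\nu = (1-r) \, ds + s \, dr
\end{equation}
pulls back to $ds$ on $\Sigma_{02}$ and to zero on the other two edges. For
the fibration $\R^2 \times M \to \R^2 \times B$, define a superconnection on
$\cH$ and an orthogonal connection on $V \otimes \C$ by
\begin{align}
\widetilde{\A} & = d_{\R^2} + \B +
m \left( r (\db \beta - \partial \beta) + s \, d\beta + \nu \wedge \beta \right), \\
\widetilde{\nabla} & = d_{\R^2} + (1-r-s) \nabla^V + r \nabla^C +
s \nabla^{d\beta} + \tfrac{i}{2} \, \nu J.
\end{align}
Put $\Theta = \Ah(\widetilde{\nabla}) \, e^{c_1(\nabla^L)/2}$ and
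\begin{equation} \label{eq:Phi}
\Phi = \CT \Ch(\widetilde{\A}_t) - \int_{M/B} \Theta \ch(h).
\end{equation}
This is a closed even form on $\R^2 \times B$. When integrating over
parameters, we write their differentials on the left.

\begin{definition} \label{def:kappa}
Let $\sigma_0$ be the weight zero component of $\sigma = \int_\Sigma \Phi$.
The \emph{local term} is
\begin{equation}
\kappa(\omega,h) = -4\pi \Imag \sigma_0 \in P(B).
\end{equation}
\end{definition}

By Subsection \ref{sub2.1}, $\kappa(\omega,h)$ is the fiber integral of a
universal local expression in $\omega$, $h$ and finitely many of their
derivatives. All of its ingredients commute with holomorphic base change. In
particular, its degree zero component at a point of $B$ only depends on the
metrics over that point. This is the number $\kappa(g,h)$ of Theorem
\ref{thm1}.

\begin{lemma} \label{lem:edges}
\begin{enumerate}
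\item The pullback of $\Phi$ to $\Sigma_{02} \times B$ vanishes.
\item The pullback of $\Phi$ to $\Sigma_{01} \times B$ is real.
\item The form $\int_{\Sigma_{12}} \Phi$ has negative weight.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). On this edge, $\widetilde{\A}$ is the Bismut superconnection of
$[0,1] \times M \to [0,1] \times B$ plus $m(H)$, where $H = d(s\beta)$. Since
$-2\beta(v,w) = \frac{i}{2} g(Jv,w)$, we have $\widetilde{\nabla} = \nabla^H$.
Now apply Proposition \ref{prop:local}.

(2). On this edge, $\widetilde{\A}_t$ is unitary and $\widetilde{\nabla}$ is
a real connection.

(3). Parametrize the edge by $s$. Then
\begin{equation}
\widetilde{\A} = ds \wedge \partial_s + \B + m(\db\beta + (2s-1) \partial\beta).
\end{equation}
Proposition \ref{prop:dolb} and Lemma \ref{lem:trans}.(1) show that
$\int_{\Sigma_{12}} \Ch(\widetilde{\A}_t)$ has negative weight for every $t$.
The same is then true of its constant term.

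Next, put $\nabla(s) = (1-s) \nabla^C + s \nabla^{d\beta}$. The curvature of
$\widetilde{\nabla}$ on the edge is
\begin{equation}
\nabla(s)^2 + ds \wedge (\nabla^{d\beta} - \nabla^C).
\end{equation}
By Lemma \ref{lem:hol}, $\nabla(s)^2$ has no component of type $(0,2)$, and
$\nabla^{d\beta} - \nabla^C$ has type $(1,0)$. So the coefficient of $ds$ in
$\Theta \ch(h)$ has negative weight on $M$. Integration over the fibers
preserves weights, which proves the claim.
\end{proof}

\begin{proposition} \label{prop:kappa}
The form $\mu = \int_{\Sigma_{01}} \Phi$ equals $d^c \kappa(\omega,h)$ up to
an exact form, and
\begin{equation} \label{eq:main}
\alpha_0 - \int_{M/B} \Td(g) \ch(h) = dd^c \kappa(\omega,h).
\end{equation}
\end{proposition}
\begin{proof}
As $\Phi$ is closed, Stokes' theorem gives
\begin{equation}
\int_{\Sigma_{01}} \Phi + \int_{\Sigma_{12}} \Phi - \int_{\Sigma_{02}} \Phi = -d\sigma.
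\end{equation}
By Lemma \ref{lem:edges}, $\mu$ is real and $\mu + d\sigma$ has negative
weight. The first claim now follows from Lemma \ref{lem:dc}. Hence
\begin{equation}
dd^c \kappa(\omega,h) = d\mu = \Phi|_{p_1} - \Phi|_{p_0} = \Phi|_{p_1}.
\end{equation}
At $p_1$ the superconnection is $\D$, and $\Theta$ restricts to
$\Ah(\nabla^C) e^{c_1(\nabla^L)/2} = \Td(g)$. This proves \eqref{eq:main}.
\end{proof}

\begin{remark}
Proposition \ref{prop:kappa} makes no assumption on the direct images of $E$.
\end{remark}

\subsection{The K\"ahler case} \label{sub4.3}

Suppose that $d\omega = 0$. Then $\D = \B$. With the parameter $u = 2t^2$,
the operators $\D_t$ and $N_t$ are the superconnection and number operator of
\cite{BGS2,BK}, where the opposite sign convention is used for $\omega$. Let
$\Td'$ be the derivative of $\Td(x_1 + \epsilon, \ldots, x_n + \epsilon)$ at
$\epsilon = 0$. By \cite[Theorem 2.16]{BGS2} (see also \cite[Section 2]{BK}),
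\begin{equation} \label{eq:theta0}
\theta_0 = \int_{M/B} \left( n \Td(g) - \Td'(g) \right) \ch(h)
\quad \text{modulo } P^0(B).
\end{equation}

\begin{proposition} \label{prop:kahler}
If $d\omega = 0$ then $\kappa(\omega,h) \in P^0(B)$. In particular, its degree
zero component vanishes.
\end{proposition}
\begin{proof}
The Clifford action of the vertical part of $\omega$ is $i(2N-n)$. So
\begin{equation}
\widetilde{\A}_t = d_{\R^2} + \B_t + \tfrac12 \, \nu \left( N_t - \tfrac{n}{2} \right).
\end{equation}
As $\nu \wedge \nu = 0$, the part of $\CT \Ch(\widetilde{\A}_t)$ of degree two
on $\R^2$ is
\begin{equation}
- \frac{d\nu}{4\pi i} \left( \theta_0 - \frac{n}{2} \alpha_0 \right).
\end{equation}

By Lemma \ref{lem:hol}, the real connections $\nabla^V = \nabla^{d\beta}$ and
$\nabla^C$ have the same $(0,1)$-part, so they are equal. Proposition
\ref{prop:local} then gives $\alpha_0 = \int_{M/B} \Td(g) \ch(h)$. Also,
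$\widetilde{\nabla}$ preserves $V^{1,0}$, and its curvature there is
$(\nabla^C)^2 - \frac12 d\nu$. That is, each Chern root is shifted by
$d\nu/4\pi i$. Since $\Ah = \Td \cdot e^{-c_1/2}$, the part of $\Theta$ of
degree two on $\R^2$ is
\begin{equation}
\frac{d\nu}{4\pi i} \left( \Td'(g) - \frac{n}{2} \Td(g) \right).
\end{equation}
Hence $\sigma$ is a constant multiple of the difference of the two sides of
\eqref{eq:theta0}.
\end{proof}

\section{Torsion forms and Quillen metrics} \label{sect5}

We now add the local term to the zeta-regularized torsion. Given Proposition
\ref{prop:kappa}, the arguments follow the pattern of \cite{BGS1,BGS3,BK}.
Subsection \ref{sub5.1} proves Theorem \ref{thm2}. Subsection \ref{sub5.2}
deals with cohomology groups of varying dimension. Theorem \ref{thm1} and
Corollary \ref{cor1} are proved in Subsections \ref{sub5.3} and
\ref{sub5.4}.

\subsection{Proof of Theorem \ref{thm2}} \label{sub5.1}

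Let $\gamma^{\D}_t$ be the transgression form of the family $\D_t$. Lemma
\ref{lem:trans}.(2) and \eqref{eq:rho} give
\begin{equation} \label{eq:double}
\gamma^{\D}_t = -\frac{2}{t} \, d^c \theta_t, \qquad
\partial_t \alpha_t = -\frac{2}{t} \, dd^c \theta_t.
\end{equation}
Integrate the second equation over $[\epsilon, 1]$. The expansion of
$\alpha_\epsilon$ has no logarithmic term, so $dd^c \theta_0 = 0$.

Suppose that the fiberwise cohomology has locally constant dimension in each
degree. Let $\Pi$ be the harmonic projection, whose image we identify with
$R\pi_* E$. The connection $\Pi \D_{[1]} \Pi$ is unitary. We claim that it is
the Chern connection. Let $\nabla''$ be the middle term of \eqref{eq:dbar}. A
local holomorphic section of $R^q \pi_* E$ is represented by a
$\db^M$-closed form $\xi_0 + \xi_1 + \ldots$, where $\xi_k$ has degree $k$ on
$B$. Then $\nabla'' \xi_0 = -\db^X \xi_1$. As $\xi_0 - \Pi \xi_0$ is
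$\db^X$-exact and $[\nabla'', \db^X] = 0$, we get
$\Pi \nabla'' \Pi \xi_0 = 0$. This proves the claim.

The operator $\D_{[0]}$ is a self-adjoint Dirac-type operator whose kernel is
a vector bundle. By \cite[Theorem 9.19]{BGV}, as $t \to \infty$ we have
\begin{equation}
\alpha_t = \ch(R\pi_* E, h_{L^2}) + O(t^{-1}), \qquad
\theta_t = \theta_\infty + O(t^{-1})
\end{equation}
in the $C^\infty$-topology. Here
$\theta_\infty = \sum_q (-1)^q q \ch(R^q \pi_* E, h_{L^2})$, which is
annihilated by $d$ and $d^c$. As in \cite{BK}, put
\begin{equation} \label{eq:zeta}
\cT^\zeta = - \frac{d}{dz} \Big|_{z=0} \frac{2}{\Gamma(z)}
\int_0^\infty (2t^2)^z \, (\theta_t - \theta_\infty) \, \frac{dt}{t},
\end{equation}
where the integrals over $(0,1]$ and $[1,\infty)$ are continued separately in
$z$. Let $\FP \int_0^\infty$ denote the constant term in the expansion of
$\int_\epsilon^\infty$ in powers of $\epsilon$ and $\log \epsilon$. Then
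\begin{equation} \label{eq:fp}
\cT^\zeta = -2 \FP \int_0^\infty (\theta_t - \theta_\infty) \frac{dt}{t}
+ \left( \Gamma'(1) - \log 2 \right) (\theta_0 - \theta_\infty).
\end{equation}
It follows from \eqref{eq:double} that
\begin{equation} \label{eq:ddczeta}
dd^c \cT^\zeta = \ch(R\pi_* E, h_{L^2}) - \alpha_0.
\end{equation}
In degree zero, $\theta_t = \Str(N e^{-2t^2 \square})$. So the degree zero
component of $\cT^\zeta$ is $\sum_q (-1)^q q \log {\det}' \, \square_q$.

\begin{definition}
The torsion form is $\cT(\omega,h) = \cT^\zeta + \kappa(\omega,h)$.
\end{definition}

Its construction commutes with holomorphic base change. Part (1) of Theorem
\ref{thm2} is the sum of \eqref{eq:main} and \eqref{eq:ddczeta}. Part (3)
follows from Proposition \ref{prop:kahler}, since for closed $\omega$
equation \eqref{eq:zeta} is the definition of the Bismut--K\"ohler form.

For part (2), we recall the description of Bott--Chern classes in
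\cite[Theorem 1.29]{BGS1}. Choose metrics $(\widehat{g}, \widehat{h})$ on the
pullback bundles over $M \times \PP^1$ that restrict to $(g',h')$ at $z=0$
and to $(g,h)$ at $z = \infty$. Then modulo $P^0(M)$,
\begin{equation} \label{eq:BC}
\widetilde{\Td\ch}(g,h;g',h') =
\int_{\PP^1} \log |z|^2 \, \Td(\widehat{g}) \ch(\widehat{h}).
\end{equation}
The class $\widetilde{\ch}$ is defined in the same way.

Let $\chi_0 : \PP^1 \to [0,1]$ be a smooth function that is one near $0$ and
zero near $\infty$. Put $\widehat{\omega} = \chi_0 \omega' + (1-\chi_0)\omega$
and $\widehat{h} = \chi_0 h' + (1-\chi_0) h$. These are admissible data for
the fibration $M \times \PP^1 \to B \times \PP^1$. By the Poincar\'e--Lelong
formula $dd^c \log|z|^2 = \delta_0 - \delta_\infty$ and base change,
\begin{equation}
\int_{\PP^1} \log|z|^2 \, dd^c \cT(\widehat{\omega}, \widehat{h}) =
\cT(\omega',h') - \cT(\omega,h) \quad \text{modulo } P^0(B).
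\end{equation}
Evaluating the left-hand side by part (1) proves part (2). This completes the
proof of Theorem \ref{thm2}.

\subsection{Varying dimension} \label{sub5.2}

We now drop the assumption on the fiberwise cohomology. Suppose instead that
$(G,w)$ is a bounded complex of Hermitian holomorphic vector bundles on $B$,
with an isomorphism $G \cong R\pi_* E$ in the derived category. By Grauert's
theorem such a complex always exists locally on $B$, and its restriction to
each point computes the cohomology of the fiber \cite[Chapter III]{BS}.

The direct image of the Dolbeault complex of $E$ consists of fine sheaves,
and $G$ is locally free. Hence the isomorphism is represented by an
$\mathcal{O}_B$-linear chain map from $G$ to this direct image. Extend it to
an $\Omega(B)$-linear map $f : \Omega(B;G) \to \Omega(B;\cH)$. Then $f$ has
weight zero and intertwines $w + \db$ with $\db^M$. Its component $f_0$ of
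form degree zero is a quasi-isomorphism over every point of $B$.

On the cone $G[1] \oplus \cH$, with the usual sign rule for the shift, put
\begin{equation}
K''(s) = \begin{pmatrix} -(w + \db) & 0 \\ s f & \db^M \end{pmatrix},
\qquad s \in [0,1].
\end{equation}
This has weight one and square zero. Extend $\rho_t$ and $N_t$ to the cone by
letting $\beta^H$ act as zero on $G[1]$. Let $\K(s)_t$ be the Chern
superconnection of $\rho_t K''(s) \rho_t^{-1}$. It is the rescaling of
$\K(s)_1$, and the terms involving $f$ are smoothing operators.

The degree zero part of $\K(1)_t$ is self-adjoint and invertible, so the
relevant supertraces decay exponentially as $t \to \infty$. Define
$\cT^\zeta_{\K}$ by \eqref{eq:zeta}, using $\K(1)_t$ in place of $\D_t$ and
taking $\theta_\infty = 0$. The proof of \eqref{eq:ddczeta} gives
\begin{equation} \label{eq:cone1}
dd^c \cT^\zeta_{\K} = - \CT \Ch(\K(1)_t).
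\end{equation}

Let $\Pi_G$ be the projection onto $G[1]$, and put
\begin{equation} \label{eq:psi}
\psi_t = 2 \int_0^1 \varphi \Str \left( \Pi_G
\left( e^{-\K(s)_t^2} - e^{-\K(0)_t^2} \right) \right) \frac{ds}{s}.
\end{equation}
The supertrace is smooth in $s$ and vanishes at $s=0$. Hence the integral
converges, and it has an asymptotic expansion as $t \to 0$.

\begin{proposition} \label{prop:cone}
The form $\cT_G = \cT^\zeta_{\K} + \CT \psi_t + \kappa(\omega,h) \in P(B)$
satisfies
\begin{equation}
dd^c \cT_G = \ch(G) - \int_{M/B} \Td(g) \ch(h),
\end{equation}
where $\ch(G)$ is the alternating sum of the Chern character forms of the
bundles $G^j$. The degree zero component of $\CT \psi_t$ vanishes.
\end{proposition}
\begin{proof}
For $s > 0$ we have $\partial_s K''(s) = [-\Pi_G/s, K''(s)]$. By Lemma
\ref{lem:trans}.(2),
\begin{equation}
\partial_s \Ch(\K(s)_t) = \frac{2}{s} \, dd^c \, \varphi
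\Str \left( \Pi_G \, e^{-\K(s)_t^2} \right).
\end{equation}
At $s=0$ the superconnection is a direct sum, so the term subtracted in
\eqref{eq:psi} is a closed element of $P(B)$. Therefore
\begin{equation} \label{eq:cone2}
dd^c \psi_t = \Ch(\K(1)_t) - \Ch(\K(0)_t).
\end{equation}
Also, $\CT \Ch(\K(0)_t) = \alpha_0 - \ch(G)$. Adding \eqref{eq:main},
\eqref{eq:cone1} and the constant term of \eqref{eq:cone2} gives the first
claim.

In degree zero, $\Str(\Pi_G e^{-\K(s)_t^2})$ is smooth up to $t=0$. Its value
there is $\Str \Pi_G$, which is independent of $s$. This gives the second
claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}} \label{sub5.3}

Part (1) follows from Definition \ref{def:kappa} and Proposition
\ref{prop:kahler}. Part (3) is the case of Theorem \ref{thm2}.(2) in which
$B$ is a point. Indeed, in that case
$\|\cdot\|^2_{g,h} = e^{\cT} \|\cdot\|^2_{L^2}$, and
$\widetilde{\ch}(R\pi_*E; h_{L^2}, h'_{L^2})$ is
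$-\log(\|\cdot\|'^{\,2}_{L^2}/\|\cdot\|^2_{L^2})$.

Part (2) is local on $B$, so we can use a complex $G$ as in Subsection
\ref{sub5.2}. Choose any $\omega$ that induces $g$. By definition,
$\lambda(E) = \det G$, and $f_0$ identifies its fibers with the determinants
of the cohomology. Let $\|\cdot\|_G$ be the smooth metric on $\lambda(E)$
that comes from the metrics on $G$. Let $\tau_G$ be the degree zero component
of $\cT^\zeta_{\K}$, which is a smooth function on $B$.

\begin{lemma} \label{lem:quillen}
We have $\|\cdot\|_Q^2 = e^{\tau_G} \|\cdot\|_G^2$.
\end{lemma}
\begin{proof}
We work over a single point of $B$. Let $v$ be the differential of the cone
of $f_0$, and let $\square^v$ be its Laplacian. Then
$\tau_G = \sum_q (-1)^q q \log \det \square^v_q$.

Let $\Pi$ be the harmonic projection on $\cH$ and put
$k = \db^{X*} \square^{-1} (1-\Pi)$. Then
$f_0 - \Pi f_0 = \db^X k f_0 + k f_0 w$. Regard $Y = k f_0$ as an operator of
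degree zero on the cone. It is smoothing, of finite rank and off-diagonal.
The operator $v_u = e^{uY} v e^{-uY}$ is the differential of the cone of
$(1-u) f_0 + u \Pi f_0$. The variation formula of Ray and Singer \cite{RS}
reads
\begin{equation}
\partial_u \Str \left( N e^{-\tau \square^{v_u}} \right) =
\tau \partial_\tau \Str \left( (Y + Y^*) e^{-\tau \square^{v_u}} \right).
\end{equation}
As the cone is acyclic, it follows that the $u$-derivative of $\tau_G$ is
$\Str(Y + Y^*) = 0$. So we can replace $f_0$ by $\Pi f_0$. This does not
change the induced map on cohomology.

The cone is now the orthogonal direct sum of $\Ker \Pi$ and the finite
dimensional cone of $\Pi f_0 : G \to \Ker \square$. The first summand
contributes the factor $\|\cdot\|_Q^2 / \|\cdot\|_{L^2}^2$ to $e^{\tau_G}$.
For a finite dimensional acyclic complex,
$\prod_q (\det \square_q)^{(-1)^q q}$ is the squared norm of the canonical
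element of the determinant line. Hence the second summand contributes
$\|\cdot\|_{L^2}^2 / \|\cdot\|_G^2$. This proves the lemma.
\end{proof}

Let $\cT_G^{(0)}$ be the degree zero component of $\cT_G$. By Lemma
\ref{lem:quillen} and Proposition \ref{prop:cone},
\begin{equation}
\|\cdot\|^2_{g,h} = e^{\cT_G^{(0)}} \|\cdot\|_G^2.
\end{equation}
So this metric is smooth, with first Chern form
$c_1(\det G, \|\cdot\|_G) - dd^c \cT_G^{(0)}$. By Proposition
\ref{prop:cone}, this is the $(1,1)$-component of $\int_{M/B} \Td(g) \ch(h)$.
This completes the proof of Theorem \ref{thm1}.

\subsection{Proof of Corollary \ref{cor1}} \label{sub5.4}

Under the hypotheses of the corollary, $\pi_* K_{M/B}$ is a line bundle and
the evaluation map $\pi^* \pi_* K_{M/B} \to K_{M/B}$ is an isomorphism. The
$L^2$-metric $\left| \int_X \eta \wedge \overline{\eta} \right|$ on
holomorphic $n$-forms $\eta$ involves no choices. Call $g$ \emph{normalized}
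if the evaluation map is an isometry. Each conformal class contains a unique
normalized metric. For such a metric,
\begin{equation}
c_1(V^{1,0}, g) = - \pi^* c_1(\pi_* K_{M/B}, h_{L^2}).
\end{equation}

Give the bundles $\Omega^p_{M/B}$ the metrics induced by $g$, and give the
lines $\lambda(\Omega^p_{M/B})$ the metrics of Theorem \ref{thm1}. In terms
of the Chern roots $x_j$ of $V^{1,0}$, we have the identity \cite{BCOV}
\begin{align}
\Td \cdot \sum_p (-1)^p p \ch(\Omega^p_{M/B}) & = - c_n \sum_j \frac{1}{e^{x_j} - 1} \\
& = - c_{n-1} + \frac{n}{2} c_n - \frac{1}{12} c_1 c_n + \ldots, \notag
\end{align}
where the omitted terms have higher degree. Since $\int_X c_n = \chi$,
Theorem \ref{thm1}.(2) gives the stated Chern form.

It remains to show that the metric is independent of the normalized metric
$g$. Two normalized metrics on $X$ can be included in a family of normalized
metrics on $X \times \PP^1 \to \PP^1$. For this family, the formula just
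proved gives a vanishing Chern form. So the logarithm of the norm of a
nonzero constant section is harmonic on $\PP^1$, and hence constant. This
proves the corollary.

\section{Differential $K$-theory} \label{sect6}

In this section $B$ is compact. Subsection \ref{sub6.1} recalls what we need
from \cite{FL,GL} and defines $\pi_!$. Subsection \ref{sub6.2} proves Theorem
\ref{thm3}.

\subsection{Pushforward} \label{sub6.1}

We use the Hilbert bundle model of \cite{GL}, with real forms and with the
factors of $2\pi i$ from Subsection \ref{sub2.1}. It is convenient here
because $\B$ and $\D$ both define cocycles, even though the kernel of
$\B_{[0]}$ need not be a vector bundle when that of $\D_{[0]}$ is.

A unitary superconnection $\A$ on $\cH$ defines a class
$[\cH, \A] \in \check{K}^0(B)$ with curvature $\Ch(\A)$. The map $a$ vanishes
on exact forms, and $a(\eta)$ has curvature $d\eta$. Write $\gamma^{\A}_t$
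for the transgression form of the family $\A_t$. We use three facts.
\begin{enumerate}
\item[(K1)] If the degree zero parts of $\A(0)$ and $\A(1)$ differ by an
operator of order zero, and $\A(u)$ is the linear path between them, then
\[
[\cH, \A(1)] - [\cH, \A(0)] = a \left( \int_0^1 \gamma(u) \, du \right).
\]
This is one of the defining relations in \cite[Subsection 4.1]{GL}.
\item[(K2)] The topological index of $[E]$, for the Riemannian and spin$^c$
structures of Subsection \ref{sub4.1}, satisfies
\[
\ind^{top}[E] = [\cH, \B] - a \left( \int_0^1 \gamma^{\B}_t \, dt \right).
\]
The integral converges. The right-hand side is the analytic index
\cite[Theorem 2]{GL}, and its equality with the topological index is the main
theorem of \cite{FL}.
\item[(K3)] If $\Ker \A_{[0]}$ is a vector bundle, equipped with the
projected connection, then
\[
[\Ker \A_{[0]}] - [\cH, \A] = a \left( \int_1^\infty \gamma^{\A}_t \, dt \right).
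\]
This follows from \cite[Subsection 4.3]{GL} and the large time estimates of
\cite[Section 9.3]{BGV}, as explained in \cite[Subsection 5.3]{GL}.
\end{enumerate}

The curvature of $\ind^{top}[E]$ involves $\Ah(\nabla^V) e^{c_1(\nabla^L)/2}$.
The real Chern--Simons form $\vartheta = \int_{\Sigma_{01}} \Theta$ on $M$
satisfies
\begin{equation}
d\vartheta = \Td(g) - \Ah(\nabla^V) e^{c_1(\nabla^L)/2}.
\end{equation}
We change the orientation by $\vartheta$. That is, we put
\begin{equation} \label{eq:shriek}
\pi_![E] = \ind^{top}[E] + a \left( \int_{M/B} \vartheta \wedge \ch(h) \right).
\end{equation}
This class involves no spectral data, and its curvature is
$\int_{M/B} \Td(g) \ch(h)$. If $d\omega = 0$ then $\vartheta = 0$.

\subsection{Proof of Theorem \ref{thm3}} \label{sub6.2}

Write $\equiv$ for equality modulo exact forms. Put
$\mu_t = \int_{\Sigma_{01}} \Ch(\widetilde{\A}_t)$. This is the integrated
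transgression form of the linear path from $\B_t$ to $\D_t$. By (K1), (K2)
and (K3),
\begin{equation} \label{eq:k1}
[R\pi_* E] - \ind^{top}[E] =
a \left( \int_0^1 \gamma_t^{\B} \, dt + \mu_1 + \int_1^\infty \gamma_t^{\D} \, dt \right).
\end{equation}
Stokes' theorem on $[\epsilon,1] \times \Sigma_{01}$ gives
\begin{equation} \label{eq:k2}
\int_\epsilon^1 \gamma_t^{\B} \, dt + \mu_1 \equiv
\mu_\epsilon + \int_\epsilon^1 \gamma_t^{\D} \, dt.
\end{equation}
As $\epsilon \to 0$, the left-hand side converges, while the right-hand side
has an expansion in powers of $\epsilon$ and $\log \epsilon$. The exact forms
are a closed subspace of $\Omega(B)$, so we can compare coefficients modulo
exact forms. By \eqref{eq:double}, the coefficient of $\log \epsilon$ gives
$d^c \theta_0 \equiv 0$. The constant terms show that the argument of $a$ in
\eqref{eq:k1} is, modulo exact forms,
\begin{equation}
\CT \mu_t + \FP \int_0^\infty \gamma_t^{\D} \, dt.
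\end{equation}
By \eqref{eq:Phi} and Proposition \ref{prop:kappa},
\begin{equation}
\CT \mu_t \equiv d^c \kappa(\omega,h) + \int_{M/B} \vartheta \wedge \ch(h).
\end{equation}
Since $d^c \theta_0 \equiv 0$ and $d^c \theta_\infty = 0$, equations
\eqref{eq:double} and \eqref{eq:fp} give
\begin{equation}
\FP \int_0^\infty \gamma_t^{\D} \, dt \equiv d^c \cT^\zeta.
\end{equation}
Substituting into \eqref{eq:k1} and using \eqref{eq:shriek}, we obtain
\begin{equation}
[R\pi_* E] - \pi_![E] = a \left( d^c \cT^\zeta + d^c \kappa(\omega,h) \right)
= a \left( d^c \cT(\omega,h) \right).
\end{equation}
This proves Theorem \ref{thm3}.

\begin{thebibliography}{99}

\bibitem{BS} C. B\u{a}nic\u{a} and O. St\u{a}n\u{a}\c{s}il\u{a},
\emph{Algebraic methods in the global theory of complex spaces}, Wiley,
London, 1976.

\bibitem{BGV} N. Berline, E. Getzler and M. Vergne,
\emph{Heat kernels and Dirac operators}, Grundlehren Math. Wiss. 298,
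Springer, Berlin, 1992.

\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa,
Kodaira--Spencer theory of gravity and exact results for quantum string
amplitudes, Comm. Math. Phys. 165 (1994), 311--427.

\bibitem{Bi86} J.-M. Bismut, The Atiyah--Singer index theorem for families of
Dirac operators: two heat equation proofs, Invent. Math. 83 (1986), 91--151.

\bibitem{Bi89} J.-M. Bismut, A local index theorem for non K\"ahler
manifolds, Math. Ann. 284 (1989), 681--699.

\bibitem{Bi13} J.-M. Bismut,
\emph{Hypoelliptic Laplacian and Bott--Chern cohomology}, Progr. Math. 305,
Birkh\"auser, 2013.

\bibitem{BGS1} J.-M. Bismut, H. Gillet and C. Soul\'e, Analytic torsion and
holomorphic determinant bundles I, Comm. Math. Phys. 115 (1988), 49--78.

\bibitem{BGS2} J.-M. Bismut, H. Gillet and C. Soul\'e, Analytic torsion and
holomorphic determinant bundles II, Comm. Math. Phys. 115 (1988), 79--126.

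\bibitem{BGS3} J.-M. Bismut, H. Gillet and C. Soul\'e, Analytic torsion and
holomorphic determinant bundles III, Comm. Math. Phys. 115 (1988), 301--351.

\bibitem{BK} J.-M. Bismut and K. K\"ohler, Higher analytic torsion forms for
direct images and anomaly formulas, J. Algebraic Geom. 1 (1992), 647--684.

\bibitem{BL} J.-M. Bismut and G. Lebeau, Complex immersions and Quillen
metrics, Publ. Math. IH\'ES 74 (1991).

\bibitem{BSW} J.-M. Bismut, S. Shen and Z. Wei, \emph{Coherent sheaves,
superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. 347,
Birkh\"auser, 2023; arXiv:2102.08129.

\bibitem{Bu} J. I. Burgos, Arithmetic Chow rings and Deligne--Beilinson
cohomology, J. Algebraic Geom. 6 (1997), 335--377.

\bibitem{EFM} D. Eriksson, G. Freixas i Montplet and C. Mourougane, BCOV
invariants of Calabi--Yau manifolds and degenerations of Hodge structures,
Duke Math. J. 170 (2021), 379--454.

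\bibitem{FLY} H. Fang, Z. Lu and K.-I. Yoshikawa, Analytic torsion for
Calabi--Yau threefolds, J. Differential Geom. 80 (2008), 175--259.

\bibitem{FL} D. Freed and J. Lott, An index theorem in differential
$K$-theory, Geom. Topol. 14 (2010), 903--966.

\bibitem{Fr} R. Friedman, On threefolds with trivial canonical bundle, in
\emph{Complex geometry and Lie theory}, Proc. Sympos. Pure Math. 53, Amer.
Math. Soc., 1991, 103--134.

\bibitem{Ge} E. Getzler, A short proof of the local Atiyah--Singer index
theorem, Topology 25 (1986), 111--117.

\bibitem{Gi} P. Gilkey, Curvature and the eigenvalues of the Laplacian for
elliptic complexes, Adv. Math. 10 (1973), 344--382.

\bibitem{GS} H. Gillet and C. Soul\'e, An arithmetic Riemann--Roch theorem,
Invent. Math. 110 (1992), 473--543.

\bibitem{GL} A. Gorokhovsky and J. Lott, A Hilbert bundle description of
differential $K$-theory, Adv. Math. 328 (2018), 661--712; arXiv:1512.07185.

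\bibitem{KM} F. Knudsen and D. Mumford, The projectivity of the moduli space
of stable curves I, Math. Scand. 39 (1976), 19--55.

\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and
Bergman kernels}, Progr. Math. 254, Birkh\"auser, 2007.

\bibitem{Pa} V. K. Patodi, An analytic proof of Riemann--Roch--Hirzebruch
theorem for Kaehler manifolds, J. Differential Geom. 5 (1971), 251--283.

\bibitem{Q1} D. Quillen, Determinants of Cauchy--Riemann operators over a
Riemann surface, Funct. Anal. Appl. 19 (1985), 31--34.

\bibitem{Q2} D. Quillen, Superconnections and the Chern character, Topology
24 (1985), 89--95.

\bibitem{RS} D. Ray and I. Singer, Analytic torsion for complex manifolds,
Ann. of Math. 98 (1973), 154--177.

\end{thebibliography}

\end{document}
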